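# Global well-posedness for infinite-energy solutions of the cubic Schrödinger equation on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional cubic Schrödinger equation, focusing or defocusing, is globally well-posed for bounded initial data with slightly more than one derivative. No decay, periodicity, smallness or spectral condition is imposed. This settles the global existence problem for bounded data left open by Dodson, Soffer and Spencer [DSS20], and it covers all smooth quasi-periodic data. The result persists under smooth bounded potentials and forces. With any positive damping, all solutions of the unforced equation decay exponentially. As a consequence, mixing for the white-forced defocusing equation with bounded data reduces to the finite-energy case.

## 1. Introduction

This paper concerns spatially non-decaying solutions of the cubic nonlinear Schrödinger (NLS) equation

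$$
\begin{cases}\partial_tu=i\partial_x^2u-2i\sigma|u|^2u-\gamma u+Vu+F,\qquad x\in\mathbb R,\\ u|_{t=0}=u_0.\end{cases}\tag{1.1}
$$

Here $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing), and $\gamma\ge0$. The complex-valued functions $V,F$ belong to $C([0,\infty);C_b^m(\mathbb R))$ for every $m$. The principal case is $\gamma=V=F=0$. The general form includes NLS with a bounded potential and the Lugiato–Lefever equation.

### 1.1. The main results

#### 1.1.1. Global well-posedness for bounded data

For $\ell>0$ and $z\in\mathbb R$, set

$$
\phi_{\ell,z}(x):=\frac1\pi\frac{\ell}{\ell^2+(x-z)^2},\qquad \langle f\rangle_\ell:=\sup_{z\in\mathbb R}\Big(\int\phi_{\ell,z}|f|^2\,dx\Big)^{1/2}.
$$

Thus $\langle f\rangle_\ell^2$ is the largest mass per unit length in a window of width $\ell$.

Fix $\psi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Let $P_{\le M}$ be the Fourier multiplier $\psi(\xi/M)$, and let $P_M:=P_{\le M}-P_{\le M/2}$. Write $\Delta_1:=P_{\le1}$ and $\Delta_N:=P_N$ for $N=2,4,\dots$. For $s>1$, our phase space is

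$$
X^s:=\Big\{f\in L^\infty(\mathbb R)\ \Big|\ \|f\|_{X^s}:=\sup_{N}N^s\langle\Delta_Nf\rangle_N<\infty\Big\}.
$$

It contains the uniformly local Sobolev space $H^s_{\rm uloc}$ and the Hölder space $C_b^s$. Unlike them, it is preserved by $e^{it\partial_x^2}$. Moreover, $\bigcap_sX^s=C_b^\infty$.

By a *solution in $X^s$* we mean a distributional solution of (1.1) that is continuous in time with values in $L^\infty$ and locally bounded in time with values in $X^s$.

**Theorem 1.1.** *Let $\sigma=\pm1$ and $s>1$. For every $u_0\in X^s$, problem (1.1) has exactly one solution in $X^s$ on $[0,\infty)$. For every $T>0$, the map $u_0\mapsto u$ is bounded and Lipschitz from bounded subsets of $X^s$ to $L^\infty(0,T;X^s)$. In particular, data in $C_b^\infty$ give solutions that stay in $C_b^\infty$.*

When $\gamma=V=F=0$, time reversal extends the solution to all $t\in\mathbb R$.

The restriction $s>1$ is sharp for boundedness, because of dispersive blow-up [BS10]. Indeed, $u_0=e^{-ix^2/4}(1+x^2)^{-1/2}$ lies in $W^{1,\infty}\cap L^2$, and its free evolution has a logarithmic singularity at $(t,x)=(1,0)$. The Duhamel term of the corresponding $L^2$ solution is bounded, by the dispersive estimate and the $L^{12}_tL^3_x$ Strichartz bound. So that solution is unbounded.

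#### 1.1.2. Growth and decay

Define the mean mass density $\varrho(f):=\inf_{\ell>0}\langle f\rangle_\ell^2\le\|f\|_\infty^2$.

**Theorem 1.2.** *Let $\sigma=\pm1$, $s>1$, $V=F=0$ and $u_0\in X^s$.*

1. *If $\gamma=0$, then for every $\lambda>C_0\varrho(u_0)$,*
$$\|u(t)\|_\infty\le C(u_0,\lambda)\,e^{\lambda|t|},\qquad t\in\mathbb R,$$
*where $C_0$ depends only on $s$.*
2. *If $\gamma>0$ and $\|u_0\|_{X^s}\le R$, then*
$$\|u(t)\|_{X^s}\le C(R,s,\gamma)(1+t)^{1/2}e^{-\gamma t},\qquad t\ge0.$$
3. *If $u_0$ is Bohr almost periodic, so is $u(t)$, and its frequency module is contained in that of $u_0$.*

Hence smooth quasi-periodic data of any size have global, spatially quasi-periodic solutions. No Diophantine condition is needed.

#### 1.1.3. The white-forced equation

For $\gamma>0$, consider

$$
du=(i\partial_x^2u-2i|u|^2u-\gamma u)\,dt+dW,\qquad W=\sum\nolimits_j\beta_je_j,\tag{1.2}
$$

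where the $\beta_j$ are independent real Brownian motions and $\sum_j\|e_j\|_{H^1}^2<\infty$. Laws are compared in the dual-Lipschitz metric associated with
$$d_{\rm loc}(f,g):=\sum\nolimits_{j\ge1}2^{-j}\big(1\wedge\|f-g\|_{L^2(-j,j)}\big).$$

**Theorem 1.3.** *Let $\|u_0\|_{X^4}\le R$. Then (1.2) has a unique solution with paths in $L^\infty_{\rm loc}([0,\infty);H^1_{\rm uloc})$. It has the following properties.*

1. *One has $u=w+v$, where $w$ solves (1.2) with $W=0$ and $w(0)=u_0$, and $\sup_t\mathbb E\|v(t)\|_{H^1}^2\le C_R$.*
2. *For $T\ge1$, let $v_T$ be the finite-energy solution of (1.2) with $v_T(T)=v(T)$. Then*
$$\mathbb E\,d_{\rm loc}\big(u(T+\sqrt T),v_T(T+\sqrt T)\big)\le C_RT^{-1/2}.$$
3. *Suppose that the laws of the finite-energy solutions converge to a measure $\mu$, uniformly for data in bounded subsets of $H^1$. Then the law of $u(t)$ converges to $\mu$, uniformly for $\|u_0\|_{X^4}\le R$.*

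The third assertion is conditional. Finite-energy mixing is studied in [NS25] for large damping, and in [NP26] for arbitrary damping with phase space $H^2$. Neither result is used here.

### 1.2. Literature review and the strategy of the proof

#### 1.2.1. Literature review

For data in $L^2(\mathbb R)$ or $L^2(\mathbb T)$, the cubic NLS equation is globally well-posed [Tsu87, Bou93]. For non-decaying data, local solutions exist in the modulation space $M_{\infty,1}$ [BO09] and in algebras of almost periodic functions [Oh15a]. They are hard to continue, because the conserved quantities are infinite.

The global results known to us either recover a finite energy or use special structure in the data. They treat

- data whose modulus tends to a constant [Zhi01];
- finite-energy perturbations of periodic data [KK22];
- slowly decaying data in $L^p$-based spaces with $p<\infty$ [DSS21, Sch22, Kla23];
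- classes of limit periodic data [BE97, Oh15b];
- samples of the Gibbs measure [Bou00].

Most of these concern the defocusing sign. Dodson, Soffer and Spencer [DSS20] studied general bounded data. They obtained global bounds on the lattice and for a regularized nonlinearity on $\mathbb R$. For the equation itself their result is local in time.

For the Korteweg–de Vries equation, Kotani [Kot24] constructed global solutions for smooth bounded data by spectral theory; see also [CKV24]. Such methods use a self-adjoint Lax operator, so they are natural for the unperturbed defocusing NLS equation as well. We know of no comparable result in the focusing case, or in the presence of $\gamma$, $V$ or $F$.

#### 1.2.2. The strategy of the proof

For Theorem 1.3, we follow the scheme by which Zhao [Zha26] treats infinite-energy Navier–Stokes flows in a pipe. The solution is split into a homogeneous infinite-energy flow and a finite-energy remainder. The homogeneous flow is controlled by a weighted energy bootstrap that goes back to [Zel07, AZ14]. In that bootstrap the width of the weight is chosen after the size of the data, so that the energy flux becomes a small error. Up to normalization, $\phi_{\ell,z}$ is the square of the weight used there.

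Theorems 1.1 and 1.2 also use a weighted bootstrap, but two obstacles arise for NLS, which we describe heuristically.

*Widening the weight gains nothing.* If the mass density is $a^2$, a window of width $\ell$ holds mass $a^2\ell$. This mass may concentrate at frequency $a^2\ell$. It then crosses the window in time $a^{-2}$, whatever $\ell$ is.

We therefore let the width grow like $e^{\lambda t}$, with $\lambda\gg a^2$. The distance travelled up to time $t$ is then about $a^2\ell(t)/\lambda$, a small fraction of the current width. So the density in the current window stays close to its initial value for all time. Time-dependent windows were used at a similar borderline for infinite particle systems in [FD77].

*The flux loses derivatives.* High frequencies arrive from arbitrarily far away. We give each frequency $N$ its own window, of width proportional to $N$, and control it by a local conservation law. These laws come from the Riccati form of the Zakharov–Shabat system [ZS72, WSK75].

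The idea of combining several spectral parameters to isolate a frequency band is taken from [KVZ18, KT18]. Spatially localized versions of the laws were exploited in [HKV24]. The new element here is a norm, varying with both time and frequency, in which the weighted estimates close.

### 1.3. Further discussion

We do not claim that the exponential bound in Theorem 1.2 is optimal, and we do not address almost periodicity in time. The algebra in Section 3 is specific to the cubic nonlinearity. Theorem 1.3 is proved only for the defocusing sign.

### Organization of the paper

Section 2 introduces the weighted norms, and Section 3 constructs almost conserved functionals. Section 4 contains the bootstrap and the proofs of Theorems 1.1 and 1.2. Theorem 1.3 is proved in Section 5. The local theory is in the Appendix.

### Notations

A *smooth solution* is one that is $C^1$ in time with values in every $C_b^m$. In Sections 2, 3 and 4.1 we fix $s\in(1,\frac32]$, and constants depend only on $s$.

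For real $k\ne0$, put $S_k:=k(k+\partial_x)^{-1}$. This is convolution with the probability density $|k|e^{-ky}\mathbf 1_{\{ky>0\}}$, and
$$\partial_xS_k=k(1-S_k).$$

## 2. Weighted norms with frequency-dependent width

### 2.1. Basic properties

**Lemma 2.1.** *Let $\ell,\ell'>0$, let $\phi=\phi_{\ell,z}$, and let $\nu$ be a finite measure. Then*

$$
\langle\nu*f\rangle_\ell\le|\nu|(\mathbb R)\langle f\rangle_\ell,\qquad \langle f\rangle_\ell\le\max\{1,\ell'/\ell\}^{1/2}\langle f\rangle_{\ell'},\tag{2.1}
$$

$$
|\phi^{(j)}|\le C_j\ell^{-j}\phi,\qquad \phi(x-y)\le(1+|y|/\ell)^2\phi(x).\tag{2.2}
$$

*If $\operatorname{supp}\hat f\subset[-2M,2M]$, then*

$$
\langle f'\rangle_\ell\lesssim M\langle f\rangle_\ell,\qquad\text{and}\qquad\|f\|_\infty\lesssim(M\ell)^{1/2}\langle f\rangle_\ell\quad\text{if }M\ell\ge1.\tag{2.3}
$$

*Proof.* The first bound follows from translation invariance and the Minkowski inequality. For the second, note that $\phi_{\ell,0}=\phi_{\ell-\ell',0}*\phi_{\ell',0}$ if $\ell>\ell'$, and $\phi_{\ell,0}\le(\ell'/\ell)\phi_{\ell',0}$ otherwise. The bounds (2.2) are elementary.

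For (2.3), write $f=\kappa*f$, where $\kappa$ is the kernel of $P_{\le2M}$. Then $\|\kappa'\|_{L^1}\lesssim M$, and $\int|\kappa|^2/\phi_{\ell,0}\lesssim M\ell+(M\ell)^{-1}$. Apply (2.1) and the Cauchy–Schwarz inequality. ∎

For real $N>0$, introduce the band-pass filter

$$
h_N:=N\partial_x^2\prod_{m=1}^3(\sqrt m\,N+\partial_x)^{-1}=6^{-1/2}N^{-2}\partial_x^2S_NS_{\sqrt2N}S_{\sqrt3N}.
$$

By partial fractions, its kernel is real and bounded by $CNe^{-N|y|}$. From $\partial_xS_k=k(1-S_k)$ and (2.1), we get

$$
\langle h_Nf\rangle_\ell+N^{-1}\langle\partial_xh_Nf\rangle_\ell\lesssim\min\{\langle f\rangle_\ell,\,N^{-2}\langle f''\rangle_\ell\}.\tag{2.4}
$$

The symbol of $P_N$ divided by that of $h_N$ is a dilate of a fixed $C_c^\infty$ function. Hence

$$
\langle P_Nf\rangle_\ell\lesssim\langle h_Nf\rangle_\ell.\tag{2.5}
$$

### 2.2. The main norm

For a frequency $n\ge1$ and a time scale $\tau$ with $\tau n^2\ge1$, define

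$$
\|f\|_{n,\tau}:=\max\Big\{\langle f\rangle_{\tau n},\ \sup_{N\ge n}(N/n)^s\langle h_Nf\rangle_{\tau N}\Big\}.
$$

The supremum is over real $N$. This norm is invariant under complex conjugation.

**Lemma 2.2.** *Let $f\in C_b^\infty$, $b:=\|f\|_{n,\tau}$, $N\ge n$ and $\ell\ge\tau n$. Then*

$$\|f\|_\infty\lesssim b\sqrt\tau\,n,\tag{2.6}$$

$$\langle f(\cdot-y)-f\rangle_{\tau N}\lesssim bn(|y|+N^{-1}),\tag{2.7}$$

$$\langle\partial_xh_Nf\rangle_{\tau N}\lesssim bN(n/N)^s,\tag{2.8}$$

$$\Big|\int\phi_{\ell,z}'\,\bar ff'\Big|\lesssim b^2n/\ell,\tag{2.9}$$

$$\|Vf\|_{n,\tau}\lesssim\|V\|_{C_b^2}\,b.\tag{2.10}$$

*Moreover,*

$$
\|f\|_{n,\tau}\le\max\big\{\langle f\rangle_{\tau n},\ C(1+\tau^{-1/2})n^{-s}\|f\|_{X^s}\big\}.\tag{2.11}
$$

*Proof.* **Step I.** Write $f=\sum_Mf_M$ over $M=n,2n,4n,\dots$, with $f_n:=P_{\le n}f$ and $f_M:=P_Mf$ for $M>n$. By (2.5) and (2.1),

$$
\langle f_M\rangle_{\tau N}\lesssim b\,(n/M)^s\max\{1,M/N\}^{1/2},\qquad N\ge n.\tag{2.12}
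$$

Taking $N=M$ and using (2.3) gives $\|f_M\|_\infty\lesssim b\sqrt\tau\,n\,(n/M)^{s-1}$. This is summable because $s>1$, which proves (2.6).

For (2.7), bound the increment of $f_M$ by $CM|y|\langle f_M\rangle_{\tau N}$ when $M\le N$. When $M>N$, bound it by $2\langle f_M\rangle_{\tau N}$. Then sum, using (2.12).

**Step II.** Since $\frac12<s<2$,

$$
\sum_M\min\{1,M/N\}^2\max\{1,M/N\}^{1/2}(n/M)^s\lesssim(n/N)^s.\tag{2.13}
$$

Together with (2.3), (2.4) and (2.12), this gives (2.8). It also gives (2.10), because $\langle(Vf_M)''\rangle_{\tau N}\lesssim\|V\|_{C_b^2}M^2\langle f_M\rangle_{\tau N}$.

The same summation, applied to the pieces $\Delta_Mf$, shows that $\langle h_Nf\rangle_N\lesssim N^{-s}\|f\|_{X^s}$ for $N\ge1$. With (2.1), this proves (2.11).

**Step III.** In $\int\phi_{\ell,z}'\bar f_Mf_{M'}'$, integrate by parts if necessary, so that the derivative falls on the lower frequency or on the weight. We have $\ell^{-1}\le n$ and $\langle f_M\rangle_\ell\le\langle f_M\rangle_{\tau n}\lesssim b(n/M)^{s-1/2}$. So the left-hand side of (2.9) is at most

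$$
\frac{Cb^2}{\ell}\sum_{M'\le M}M'\Big(\frac n{M'}\Big)^{s-\frac12}\Big(\frac nM\Big)^{s-\frac12}\lesssim\frac{b^2n}{\ell}.\qquad∎
$$

Let $\mathcal M_N:=h_N^{\mathsf T}h_N$, where $\mathsf T$ denotes the transpose. Its symbol is

$$
\frac{Y^2}{(1+Y)(2+Y)(3+Y)},\qquad Y=\xi^2/N^2.
$$

**Lemma 2.3.** *Let $N\ge n$, $\ell=\tau N$ and $\phi=\phi_{\ell,z}$. For $f,g\in C_b^\infty$, $j\in\{0,1,2\}$ and $m\in\{0,1\}$,*

$$
\Big|\int\phi^{(j)}f\,\partial_x^m\mathcal M_Ng\Big|\lesssim\ell^{-j}N^m(n/N)^{2s}\|f\|_{n,\tau}\|g\|_{n,\tau},\tag{2.14}
$$

$$
\Big|\int\phi f\mathcal M_N\bar f-\int\phi|h_Nf|^2\Big|\lesssim(\tau n^2)^{-1}(n/N)^{2s}\|f\|^2_{n,\tau}.\tag{2.15}
$$

*Proof.* Put $G:=\partial_x^mh_Ng$. The integral in (2.14) equals

$$
\int\phi^{(j)}(h_Nf)\,G+\int\big([h_N,\phi^{(j)}]f\big)\,G.
$$

By (2.2),
$$|\phi^{(j)}(x-y)-\phi^{(j)}(x)|\lesssim\ell^{-j-1}|y|(1+|y|/\ell)^2\phi(x).$$
The kernel bound for $h_N$ then shows that the commutator term is $O(\ell^{-j}(N\ell)^{-1}\langle f\rangle_\ell\langle G\rangle_\ell)$.

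Now $(N\ell)^{-1}=(\tau n^2)^{-1}(n/N)^2$. Also $\langle G\rangle_\ell\lesssim N^m(n/N)^s\|g\|_{n,\tau}$, by the definition of the norm and (2.8). Both estimates follow. ∎

## 3. Almost conserved functionals

This section shows that the local mass at frequency $N$ is almost conserved after a nonlinear correction.

**Proposition 3.1.** *There is $c_0\in(0,1)$ with the following property. For each $N,\tau,z$, there is a functional $I=I_{N,\tau,z}$ defined on $\{\|u\|_\infty<N/4\}$ and independent of $n$. Suppose that $u$ is a smooth solution of (1.1), and that at a given time*

$$
1\le n\le N,\qquad\tau n^2\ge1,\qquad\|u\|_{n,\tau}\le b,\qquad\tau b^2\le c_0.
$$

*Then, at that time, $I$ is defined and*

$$
\Big|I-\int\phi_{\tau N,z}|h_Nu|^2\Big|\lesssim\Big(\frac1{\tau n^2}+\tau b^2\Big)b^2\Big(\frac nN\Big)^{2s},\tag{3.1}
$$

$$
\Big|\frac{dI}{dt}+2\gamma I\Big|\lesssim\Big(\frac{b^2}\tau+\gamma\tau b^4+b\|Vu+F\|_{n,\tau}\Big)\Big(\frac nN\Big)^{2s}.\tag{3.2}
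$$

### 3.1. The Riccati equation

Let $q,r\in C_b(\mathbb R)$ satisfy $\|q\|_\infty,\|r\|_\infty\le A<|k|/4$. The map $\Gamma\mapsto k^{-1}S_k(r-q\Gamma^2)$ is a contraction of the unit ball of $C_b$. Its fixed point satisfies

$$
\Gamma_x+k\Gamma=r-q\Gamma^2,\qquad\|\Gamma\|_\infty\le2A/|k|.
$$

It is holomorphic in $(q,r)$, being a uniform limit of polynomial iterates. Its derivative $D\Gamma[p,p']$ is the unique bounded solution $Z$ of

$$
(\partial_x+k+2q\Gamma)Z=p'-p\Gamma^2.\tag{3.3}
$$

Put $g_k:=k\Gamma$. Then
$$g_k=S_k(r-k^{-2}qg_k^2),\qquad\|g_k\|_\infty\le2A.$$

**Lemma 3.2.** *Let $u$ be a smooth solution of $u_t=i(u_{xx}-2\sigma|u|^2u)+p$ with $\|u\|_\infty<|k|/4$. Take $q=u$ and $r=\sigma\bar u$. Then*

$$
\partial_t(qg_k)=i\partial_xJ_k+D(qg_k)[p,\sigma\bar p],\qquad J_k:=(qg_k)_x+2k(qg_k-qr)+k^{-1}q^2g_k^2.
$$

*Proof.* By the chain rule, it suffices to compute the contribution of $q_t=i(q_{xx}-2q^2r)$ and $r_t=-i(r_{xx}-2qr^2)$. Set

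$$
Z:=i\big[kr-r_x-(k^2-2qr)\Gamma-(q_x+kq)\Gamma^2\big].
$$

Substitute $\Gamma_x=r-k\Gamma-q\Gamma^2$ into $-i(\partial_x+k+2q\Gamma)Z$. The coefficients of $1,\Gamma,\Gamma^2,\Gamma^3$ are, respectively,

$$
-r_{xx}+2qr^2,\qquad0,\qquad-q_{xx}+2q^2r,\qquad0.
$$

So $Z$ solves (3.3) with $(p,p')=(q_t,r_t)$, and therefore $\Gamma_t=Z$. It follows that

$$
(q\Gamma)_t=i\big[q_{xx}\Gamma+kqr-qr_x-k^2q\Gamma-q(q_x+kq)\Gamma^2\big]=i\partial_x\big[-qr+(q_x+kq)\Gamma\big].
$$

Multiply by $k$, and use $q_xg_k=(qg_k)_x-kqr+kqg_k+k^{-1}q^2g_k^2$. ∎

Define the remainders $E_k$ and $\tilde E_k$ by

$$
qg_k=qS_kr-k^{-2}q^2r^2+E_k,\qquad q^2g_k^2=q^2r^2+k^2\tilde E_k.\tag{3.4}
$$

**Lemma 3.3.** *Let $n\le N\le|k|\le2N$ and $\phi=\phi_{\tau N,z}$. Let $q,r\in C_b^\infty$ satisfy $\|q\|_{n,\tau},\|r\|_{n,\tau}\le b$, where $\tau b^2\le c_0$. If $c_0$ is small enough, then*

$$
\int\phi\,(|E_k|+|\tilde E_k|)\lesssim\tau b^4(n/N)^3,\tag{3.5}
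$$

$$
\int\phi\,|DE_k[p,p']|\lesssim\tau b^3(n/N)^3\max\{\|p\|_{n,\tau},\|p'\|_{n,\tau}\}.\tag{3.6}
$$

*Proof.* By (2.6), we may take $A=Cb\sqrt\tau\,n$, which is less than $N/4$ for small $c_0$. Then $A^2k^{-2}\lesssim\tau b^2(n/N)^2$. All brackets in this proof have width $\tau N$.

Integrating (2.7) against the kernel of $S_k$ gives

$$
\langle(S_k-1)r\rangle\lesssim bn/N,\qquad\langle(S_k-1)(qr^2)\rangle\lesssim A^2bn/N.
$$

Consequently,
$$\langle g_k-r\rangle\le\langle(S_k-1)r\rangle+4A^2k^{-2}\langle q\rangle\lesssim bn/N.$$
Since

$$
E_k=-k^{-2}q\big[S_k\big(q(g_k^2-r^2)\big)+(S_k-1)(qr^2)\big],\qquad\tilde E_k=k^{-2}q^2(g_k^2-r^2),
$$

the Cauchy–Schwarz inequality bounds the left-hand side of (3.5) by $Ck^{-2}A^2\cdot b\cdot bn/N$. This proves (3.5).

After dividing $c_0$ by $4$, the same bound holds for $(q+\zeta p,r+\zeta p')$ whenever $\zeta\in\mathbb C$ and $|\zeta|\max\{\|p\|_{n,\tau},\|p'\|_{n,\tau}\}\le b$. Cauchy's formula in $\zeta$ gives (3.6). ∎

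### 3.2. Proof of Proposition 3.1

**Step I.** Let $k$ range over $\{\pm N,\pm\sqrt2N,\pm\sqrt3N\}$, and set

$$
c_{\pm N}=\tfrac14,\qquad c_{\pm\sqrt2N}=-1,\qquad c_{\pm\sqrt3N}=\tfrac34.
$$

The symbol of $S_k+S_{-k}$ is $2k^2/(k^2+\xi^2)$, and

$$
\frac1{2(1+Y)}-\frac4{2+Y}+\frac9{2(3+Y)}=\frac{Y^2}{(1+Y)(2+Y)(3+Y)}.
$$

Hence

$$
\sum_kc_kS_k=\mathcal M_N,\qquad\sum_kc_kk^{-2}=0.\tag{3.7}
$$

Take $q=u$, $r=\sigma\bar u$, $\ell=\tau N$ and $\phi=\phi_{\ell,z}$. Define

$$
I:=\sigma\sum_kc_k\operatorname{Re}\int\phi\,qg_k.
$$

By (3.4) and (3.7), the explicit quartic terms cancel. Thus $I=I_2+I_*$, where

$$
I_2:=\operatorname{Re}\int\phi\,u\mathcal M_N\bar u,\qquad I_*:=\sigma\sum_kc_k\operatorname{Re}\int\phi E_k.
$$

Since $2s\le3$, estimate (3.1) follows from (2.15) and (3.5).

**Step II.** Apply Lemma 3.2 with $p=-\gamma u+p_0$, where $p_0:=Vu+F$. This gives

$$
\frac{dI}{dt}=\sigma\sum_kc_k\int\phi'\operatorname{Im}J_k+DI[p].
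$$

The product $qr$ is real, and $k(S_k-1)=-\partial_xS_k$. So (3.4) yields

$$
\operatorname{Im}J_k=\partial_x\operatorname{Im}(qS_kr+E_k)-2\operatorname{Im}(q\,\partial_xS_kr)+k\operatorname{Im}(2E_k+\tilde E_k).
$$

By (3.7) and (3.5), the flux term equals

$$
-\operatorname{Im}\int\phi''u\mathcal M_N\bar u-2\operatorname{Im}\int\phi'u\,\partial_x\mathcal M_N\bar u+O\big((\ell^{-2}+N\ell^{-1})\tau b^4(n/N)^3\big).
$$

Since $\ell^{-2}\le N\ell^{-1}=\tau^{-1}$, estimate (2.14) bounds this by $C\tau^{-1}b^2(n/N)^{2s}$.

**Step III.** The functional $I_2$ is quadratic, so

$$
DI[-\gamma u]=-2\gamma I+2\gamma I_*-\gamma DI_*[u].
$$

By Lemma 3.3, the last two terms are $O(\gamma\tau b^4(n/N)^3)$. Finally, (2.14) and (3.6) give $|DI[p_0]|\lesssim b\|p_0\|_{n,\tau}(n/N)^{2s}$. Adding these bounds proves (3.2). ∎

## 4. Global estimates for infinite-energy solutions

### 4.1. The bootstrap in an expanding window

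**Proposition 4.1.** *There are constants $K\ge1$ and $c\in(0,1)$, depending only on $s$, such that the following holds with $C_0:=K/c$. Let $a>0$, $\lambda\ge C_0a^2$ and $n_0\ge\max\{1,\sqrt\lambda\}$. Set*

$$
\tau:=K/\lambda,\qquad n(t):=n_0e^{\lambda t},\qquad\omega(t):=\|V(t)\|_{C_b^2}+a^{-1}e^{\gamma t}\|F(t)\|_{C_b^2}.
$$

*Let $u$ be a smooth solution on $[0,T]$ with $\|u_0\|_{n_0,\tau}\le a$, and assume that $\int_0^T\omega\,dt\le c$. Then, for $0\le t\le T$,*

$$
\|u(t)\|_{n(t),\tau}\le2ae^{-\gamma t},\qquad\|u(t)\|_\infty\le n_0e^{(\lambda-\gamma)t}.\tag{4.1}
$$

*Proof.* The hypotheses give $\tau a^2\le c$ and $\tau n(t)^2\ge K$. We take $c\le c_0/4$.

The function $B(t):=e^{\gamma t}\|u(t)\|_{n(t),\tau}$ is continuous. Indeed, by (2.4) and $s<2$, large $N$ contribute uniformly little to the supremum defining the norm.

We assume that $B\le2a$ on $[0,t_1]$, and we show that $B(t_1)^2\le2a^2$. Put $b(t):=2ae^{-\gamma t}$ and $p_0:=Vu+F$. By (2.10) and $\|1\|_{n,\tau}=1$,
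$$\|p_0(t)\|_{n(t),\tau}\lesssim b(t)\omega(t).$$

**Step I.** We first bound the mass. Let $\ell:=\tau n(t_1)$, and keep $\phi:=\phi_{\ell,z}$ fixed on $[0,t_1]$. The local mass identity and (2.9) give

$$
\frac d{dt}\Big(e^{2\gamma t}\!\int\phi|u|^2\Big)=2e^{2\gamma t}\Big(\operatorname{Im}\!\int\phi'\bar uu_x+\operatorname{Re}\!\int\phi\,\bar up_0\Big)\le Ca^2\Big(\frac{n(t)}\ell+\omega(t)\Big).
$$

The exponential growth of the window enters through the bound

$$
\frac1\ell\int_0^{t_1}n(t)\,dt\le\frac{n(t_1)}{\lambda\ell}=\frac1K.
$$

Also, $\langle u_0\rangle_\ell\le\langle u_0\rangle_{\tau n_0}\le a$ by (2.1). Integrating in time and taking the supremum over $z$, we obtain

$$
e^{2\gamma t_1}\langle u(t_1)\rangle^2_{\tau n(t_1)}\le a^2\big(1+C(K^{-1}+c)\big).\tag{4.2}
$$

**Step II.** Next we bound the high frequencies. Fix $N\ge n(t_1)$, and let $I=I_{N,\tau,z}$ and $\beta(t):=a^2(n(t)/N)^{2s}$. Apply Proposition 3.1 at each $t\le t_1$, with $n=n(t)$ and $b=b(t)$. This gives

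$$
e^{2\gamma t}\Big|I-\int\phi_{\tau N,z}|h_Nu|^2\Big|\lesssim(K^{-1}+c)\beta(t),
$$

$$
\Big|\frac d{dt}(e^{2\gamma t}I)\Big|\lesssim\big(\tau^{-1}+c\gamma e^{-2\gamma t}+\omega(t)\big)\beta(t).
$$

The function $\beta$ is increasing, and $\tau^{-1}\int_0^{t_1}\beta\,dt\le\beta(t_1)/K$. Moreover, $\langle h_Nu_0\rangle_{\tau N}^2\le\beta(0)$. Hence

$$
e^{2\gamma t_1}\langle h_Nu(t_1)\rangle_{\tau N}^2\le\beta(t_1)\big(1+C(K^{-1}+c)\big).\tag{4.3}
$$

**Step III.** The constant $C$ in (4.2) and (4.3) depends only on $s$. Choose $K$ large and $c$ small so that $C(K^{-1}+c)\le1$. Then $B(t_1)^2\le2a^2$. By continuity, $B\le2a$ on all of $[0,T]$.

Finally, (2.6) gives $\|u(t)\|_\infty\le C\sqrt c\,n(t)e^{-\gamma t}$. The second bound in (4.1) follows after decreasing $c$ once more. ∎

### 4.2. Proof of Theorem 1.1

Now let $s>1$ be arbitrary. We use Proposition 4.1 and (2.11) with the exponent $\min\{s,\frac32\}$.

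**Step I.** Let $u_0\in C_b^\infty$ with $\|u_0\|_{X^s}\le R$, and fix $T>0$. By Proposition A.2, there is a smooth solution on a maximal time interval. Choose $T_0>0$ such that

$$
T_0\sup_{[0,T]}\big(\|V\|_{C_b^2}+e^{\gamma T}\|F\|_{C_b^2}\big)\le c.
$$

This choice does not depend on the data.

Take $a:=\max\{1,\|u_0\|_\infty\}$ and $\lambda:=C_0a^2$. By (2.11), there is $n_0\ge\sqrt\lambda$, bounded in terms of $R$, such that $\|u_0\|_{n_0,\tau}\le a$. Proposition 4.1 then bounds $\|u\|_\infty$ on $[0,T_0]$ for as long as the solution exists. By Proposition A.2, the solution exists on $[0,T_0]$, and its $X^s$ norm is bounded in terms of $R$.

Finitely many repetitions of this argument reach time $T$. We obtain
$$\sup_{[0,T]}\|u\|_{X^s}\le C(R,T).$$

**Step II.** For $u_0\in X^s$, let $u_0^m$ be the convolutions of $u_0$ with a smooth, nonnegative, compactly supported approximate identity. By (2.1), this increases neither $\|\cdot\|_{X^s}$ nor any $\langle\cdot\rangle_\ell$.

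By (A.1), $u_0^m\to u_0$ in $X^{s'}$ for $1<s'<s$. By Step I and (A.5), the corresponding solutions are bounded in $L^\infty(0,T;X^s)$ and Cauchy in $C([0,T];X^{s'})$. Their limit is a solution in $X^s$, with the same bound.

Uniqueness and Lipschitz dependence follow from (A.5). ∎

### 4.3. Proof of Theorem 1.2

The bounds below are uniform along the approximation just used. We may therefore assume that $u_0$ is smooth when proving the first two assertions. Since $\omega=0$, Proposition 4.1 applies for all $t\ge0$.

**Step I.** Let $\lambda>C_0\varrho(u_0)$ and $a:=\sqrt{\lambda/C_0}$. By (2.11) and the definition of $\varrho$, we have $\|u_0\|_{n_0,\tau}\le a$ for large $n_0$. So (4.1) proves the first assertion for $t\ge0$. Time reversal covers $t\le0$.

**Step II.** Let $\gamma>0$. First choose $a,\lambda,n_0$ in terms of $R$, as in Section 4.2. Then (4.1) gives $\langle u(t)\rangle_{\tau n(t)}\le2ae^{-\gamma t}$.

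Set $\lambda':=\gamma/2$, $a':=\sqrt{\lambda'/C_0}$ and $\tau':=K/\lambda'$. Choose $t_1\ge0$ with $2ae^{-\gamma t_1}\le a'$. Since $\|u(t_1)\|_{X^s}\le C_R$, estimates (2.1) and (2.11) give $\|u(t_1)\|_{n',\tau'}\le a'$ for some large $n'=n'(R)$.

Restart Proposition 4.1 at time $t_1$ with these parameters. It yields $\|u(t)\|_\infty\le C_Re^{-\gamma t/2}$ for all $t\ge0$.

Now put $y(t):=e^{\gamma t}(1+t)^{-1/2}\|u(t)\|_{X^s}$. The Duhamel formula, (A.2) and (A.3) give

$$
y(t)\le CR+C\int_0^t(1+t')^{1/2}\|u(t')\|_\infty^2\,y(t')\,dt'.
$$

By the Gronwall inequality, $y$ is bounded. This is the second assertion.

**Step III.** Fix $t$ and $1<s'<s$. The flow commutes with translations. So Theorem 1.1 in $X^{s'}$ and (A.1) give

$$
\|u(t,\cdot+y)-u(t)\|_\infty\le C(t,u_0)\,\|u_0(\cdot+y)-u_0\|_\infty^{1-s'/s},\qquad y\in\mathbb R.
$$

Thus, for every $\epsilon>0$, there is $\delta>0$ such that each $\delta$-almost period of $u_0$ is an $\epsilon$-almost period of $u(t)$. This implies almost periodicity, and it is the classical criterion for the inclusion of frequency modules. ∎

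## 5. The white-forced equation

We prove Theorem 1.3 by the decomposition and comparison argument of [Zha26, Section 5], with Theorem 1.2 supplying the decay. Since $X^4\subset C_b^2$, that theorem gives

$$
m(t):=\|w(t)\|_{C_b^2}+\|w_t(t)\|_\infty\le C_Re^{-\gamma t/2}.
$$

Constants in this section may depend on $\gamma$ and on the noise.

**Step I.** The remainder $v$ must solve

$$
dv=(iv_{xx}-iG-\gamma v)\,dt+dW,\qquad v(0)=0,\qquad G:=2|w+v|^2(w+v)-2|w|^2w.
$$

This problem is locally well-posed in the algebra $H^1$. Note that $G=\partial_{\bar v}\Phi$, where

$$
\Phi:=|w+v|^4-|w|^4-4|w|^2\operatorname{Re}(\bar wv)=\big(|v|^2+2\operatorname{Re}(\bar wv)\big)^2+2|w|^2|v|^2\ge\tfrac14|v|^4.
$$

Apply the Itô formula to $\mathcal E:=\int(|v_x|^2+|v|^2+\Phi)\,dx$. As usual, this is justified by regularization and stopping; see [dBD03]. The contributions are as follows.

- The Hamiltonian terms leave $\int(|v_x|^2+\Phi)$ unchanged.
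- The damping contributes at most $-\gamma\mathcal E$, because $\Phi$ is convex in $v$ and vanishes at $v=0$.
- The change of mass and the explicit time dependence of $\Phi$ contribute at most $Cm\int(|v|^3+m|v|^2)\le Cm(1+m)\mathcal E$.
- The Itô correction is at most $C(1+m^2+\mathcal E^{1/2})$.

Up to a local martingale, we therefore have

$$
d\mathcal E\le\big[\big(-\tfrac\gamma2+Cm(1+m)\big)\mathcal E+C(1+m^2)\big]dt.
$$

Since $m$ decays exponentially, $v$ is global and $\sup_t\mathbb E\,\mathcal E\le C_R$. This proves existence and the first assertion. The same estimate with $w=0$ gives $\sup_{t\ge T}\mathbb E\|v_T(t)\|_{H^1}^2\le C_R$.

For uniqueness, let $f$ be the difference of two solutions, and put $y:=\int\phi_{\ell,0}|f|^2$ with $\ell\ge1$. On a bounded time interval,
$$y'\le Cy+C\ell^{-1}\sqrt y,$$
where the random constant $C$ does not depend on $\ell$. Hence $y\le C\ell^{-2}$, and so $\int_{-\ell}^\ell|f|^2\le C/\ell$. Letting $\ell\to\infty$ gives $f=0$.

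**Step II.** The noise cancels in $f:=v-v_T$. Also, $|G-2|v|^2v|\lesssim|w|^2|v|+|w||v|^2$. It follows that

$$
\frac d{dt}\|f\|_{L^2}\le C_1\big(\|v\|_{H^1}^2+\|v_T\|_{H^1}^2\big)\|f\|_{L^2}+C_Re^{-\gamma t/2}\big(1+\|v\|_{H^1}^2\big).
$$

Define
$$Q:=\int_T^{T+\sqrt T}\big(1+\|v\|_{H^1}^2+\|v_T\|_{H^1}^2\big)\,dt.$$
By Step I and the Gronwall inequality,

$$
\mathbb EQ\le C_R\sqrt T,\qquad\|f(T+\sqrt T)\|_{L^2}\le C_Re^{-\gamma T/2+(C_1+1)Q}.
$$

The event $\{(C_1+1)Q>\gamma T/4\}$ has probability at most $C_RT^{-1/2}$. Outside this event, $\|f(T+\sqrt T)\|_{L^2}\le C_Re^{-\gamma T/4}$. Since $d_{\rm loc}(u,v_T)\le Cm+1\wedge\|f\|_{L^2}$, the second assertion follows.

**Step III.** Let $\Psi$ be a function with bounded-Lipschitz norm at most $1$ for $d_{\rm loc}$. Let $\mathfrak P_t$ be the finite-energy Markov semigroup. For every $\rho>0$, the Markov property and the first two assertions give

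$$
\Big|\mathbb E\Psi(u(T+\sqrt T))-\int\Psi\,d\mu\Big|\le C_RT^{-1/2}+C_R\rho^{-2}+\sup_{\|v_0\|_{H^1}\le\rho}\Big|\mathfrak P_{\sqrt T}\Psi(v_0)-\int\Psi\,d\mu\Big|.
$$

Take the supremum over $\Psi$, let $T\to\infty$, and then let $\rho\to\infty$. This proves the third assertion. ∎

## Appendix A. Local well-posedness in $X^s$

**Lemma A.1.** *For $1<s'<s$,*

$$
\|f\|_\infty\lesssim\|f\|_{X^s},\qquad\|f\|_{X^{s'}}\lesssim\|f\|_\infty^{1-s'/s}\|f\|_{X^s}^{s'/s},\tag{A.1}
$$

$$
\|fg\|_{X^s}\lesssim\|f\|_\infty\|g\|_{X^s}+\|g\|_\infty\|f\|_{X^s},\tag{A.2}
$$

$$
\|e^{it\partial_x^2}f\|_{X^s}\lesssim(1+|t|)^{1/2}\|f\|_{X^s}.\tag{A.3}
$$

*Moreover, for $f\in X^s$, the map $t\mapsto e^{it\partial_x^2}f$ is continuous with values in $X^{s'}$.*

*Proof.* By (2.3), $\|\Delta_Nf\|_\infty\lesssim N^{1-s}\|f\|_{X^s}$. Also, $\langle\Delta_Nf\rangle_N\lesssim\|f\|_\infty$. These two bounds give (A.1).

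For (A.2), write

$$
fg=\sum_{M\ge1}\Delta_Mf\,P_{\le M}g+\sum_{M\ge2}\Delta_Mg\,P_{\le M/2}f.
$$

Only the terms with $M\ge N/8$ contribute to $\Delta_N(fg)$. By (2.1), each of them has $\langle\cdot\rangle_N$ norm at most $C(M/N)^{1/2}M^{-s}$ times the right-hand side of (A.2). Summing in $M$ proves (A.2).

For (A.3), let $f_N(t):=e^{it\partial_x^2}\Delta_Nf$, which is smooth and bounded. The local mass identity and (2.3) give

$$
\Big|\frac d{dt}\int\phi_{\ell,z}|f_N|^2\Big|\lesssim N\ell^{-1}\langle f_N\rangle_\ell^2.
$$

Apply the Gronwall inequality with $\ell=N(1+|t|)$, and return to width $N$ by (2.1). This proves (A.3).

Finally, for $|t|\le1$ we have $\langle f_N(t)-f_N(0)\rangle_N\lesssim\min\{1,N^2|t|\}N^{-s}\|f\|_{X^s}$. The continuity statement follows. ∎

**Proposition A.2.** *Let $s>1$ and $u_0\in X^s$. Then (1.1) has a solution in $X^s$ on a time interval whose length is bounded below in terms of $\|u_0\|_{X^s}$. Any two solutions $u,\tilde u$ in $X^s$ on $[0,T]$ satisfy*

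$$
\sup_{[0,T]}\|u\|_{X^s}\le C_T(1+\|u_0\|_{X^s})\exp\Big(C_T\sup_{[0,T]}\|u\|_\infty^2\Big),\tag{A.4}
$$

$$
\sup_{[0,T]}\|u-\tilde u\|_{X^s}\le C\|u_0-\tilde u_0\|_{X^s}.\tag{A.5}
$$

*Here $C_T$ depends on $T,s,\gamma,V,F$, and $C$ also depends on the $X^s$ bounds of the two solutions. In particular, a solution can be continued as long as it stays bounded, and smooth data give smooth solutions on the same interval.*

*Proof.* For bounded solutions, test functions may be taken in the Schwartz class. Testing against free Schrödinger waves shows that (1.1) is equivalent to

$$
u(t)=e^{(i\partial_x^2-\gamma)t}u_0+\int_0^te^{(i\partial_x^2-\gamma)(t-t')}\big(-2i\sigma|u|^2u+Vu+F\big)(t')\,dt'.
$$

By Lemma A.1, the right-hand side is a contraction on a ball of $L^\infty(0,T;X^s)\cap C([0,T];L^\infty)$ when $T$ is small. The same lemma and the Gronwall inequality give (A.4) and (A.5). The last sentence of the proposition follows from (A.4), applied for every $s$. ∎
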